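\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[body={16cm,23cm},centering]{geometry}
\usepackage{enumerate}
\usepackage{esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Om}{\Omega}
\newcommand{\tOm}{\widetilde\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bH}{\overline{\mathcal{H}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{No Lavrentiev gap below the neo-Hookean exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

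\begin{abstract}
We study the three-dimensional elastic energy $\int |Du|^p+H(\det Du)$, where $H$ is logarithmic at zero and grows like a power at infinity. At the neo-Hookean exponent $p=2$, its infimum over homeomorphisms can exceed its minimum over their weak closure. We prove that for $1<p<2$ there is no such gap, for any bi-Lipschitz boundary datum. Every weak limit of Sobolev homeomorphisms with bounded energy can be approximated, in norm and in energy, by bi-Lipschitz homeomorphisms with the same boundary values, and these are smooth if the datum is. In particular, the Ball--Evans approximation holds in energy in this range of exponents.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and the main result}
A compressible elastic body occupying a bounded domain $\Om\subset\R^3$ is often described by an energy
\begin{equation}\label{eq:energy}
E_p(u)=\int_\Om\big[\,|Du|^p+H(\det Du)\,\big]\dd x ,
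\end{equation}
the case $p=2$ being the neo-Hookean model. Throughout the paper $H:(0,\infty)\to[0,\infty)$ is convex, is extended by $+\infty$ to $(-\infty,0]$, and satisfies
\begin{equation}\label{eq:H}
c\,(t^\beta+|\log t|)-c^{-1}\le H(t)\le c^{-1}(1+t^\beta+|\log t|)
\end{equation}
for some $\beta>1$ and $c>0$. The standard volumetric term $t^2-1-2\log t$ is of this type.

We prescribe the boundary condition as Barchiesi, Henao, Mora-Corral and Rodiac do in \cite{BHMR26}. Let $\tOm\Subset\Om$ be a smooth domain and let $b:\Om\to\R^3$ be bi-Lipschitz and orientation preserving. There are three natural classes of deformations that agree with $b$ outside $\tOm$. The smallest is
\[
\cD:=\{b\circ w:\ w\text{ is a }C^\infty\text{ diffeomorphism of }\R^3\text{ with compact support in }\tOm\},
\]
where the support of a homeomorphism is the closure of the set of points that it moves. The second is the class $\cH_p$ of homeomorphisms $u\in W^{1,p}(\Om,\R^3)$ onto $b(\Om)$ that satisfy Lusin's condition (N), equal $b$ in $\Om\setminus\tOm$ and have $E_p(u)<\infty$. The largest is the class $\bH_p$ of weak $W^{1,p}$ limits of sequences in $\cH_p$ with bounded energy.

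The direct method produces a minimiser in the largest class. For $1<p<2$ this was shown by Campbell, Dole\v{z}alov\'a and Hencl \cite{CDH25}. One would like the minimiser to be approachable by regular deformations at no extra cost. For $p=2$ it need not be: by \cite[Theorem 4.2]{BHMR26}, if $\beta<3/2$ then there are boundary data with
\begin{equation}\label{eq:gap}
\inf_{\cH_2}E_2>\inf_{\bH_2}E_2 .
\end{equation}
It is asked in \cite[Section 1.1]{BHMR26} whether such a gap also occurs for $1<p<2$. We show that under \eqref{eq:H} it does not, and that there is no gap between $\cD$ and $\cH_p$ either.

\begin{theorem}\label{th:main}
Let $1<p<2$ and assume \eqref{eq:H}. For every $u\in\bH_p$ there is a sequence $(u^j)$ in $\cD$ such that
\[
u^j\to u\ \text{ in }W^{1,p},\qquad \det Du^j\to\det Du\ \text{ in }L^\beta,\qquad \log\det Du^j\to\log\det Du\ \text{ in }L^1 ,
\]
and $E_p(u^j)\to E_p(u)$. Consequently,
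\begin{equation}\label{eq:nogap}
\inf_{\cD}E_p=\inf_{\cH_p}E_p=\min_{\bH_p}E_p .
\end{equation}
\end{theorem}

We make four comments. First, the range of $p$ cannot be extended to include $2$, because of \eqref{eq:gap}. For the data of \cite{BHMR26}, the least energy of regular deformations is in fact a discontinuous function of $p$ at the neo-Hookean exponent; see Theorem \ref{th:jump}.

Second, the theorem identifies the relaxation of $E_p$ from $\cD$. It is $E_p$ itself, on $\bH_p$. Nothing like the singular term introduced in \cite{BHMR24} for $p=2$ is needed.

Third, to our knowledge the theorem is new even when $u$ is a homeomorphism. Convergence in $W^{1,p}$ gives no control on $\int H(\det Du^j)$, and we know of no earlier approximation theorem in three dimensions that controls this term for all deformations of finite energy.

Fourth, our proof loses polynomial factors in the Jacobian, and it is the logarithm in \eqref{eq:H} that absorbs them. We do not treat functions $H$ that blow up like a negative power. Nor do we decide whether $\inf_\cD E_p=\inf_{\cH_p}E_p$ for $p\ge2$.

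\subsection{Approximation of deformations in elasticity}
The problem of approximating a Sobolev homeomorphism by diffeomorphisms goes back to Ball and Evans. One of its motivations is to know whether regular deformations, such as those of a conforming finite element method, can reach the minimal energy; see \cite{Ball01}. In the plane, approximation in the Sobolev norm was proved by Iwaniec, Kovalev and Onninen \cite{IKO11} for $p>1$ and by Hencl and Pratelli \cite{HP18} for $p=1$. It fails in $W^{1,1}$ in dimensions four and higher \cite{HV16}. In three dimensions, two recent preprints \cite{OAI1,OAI2} give approximation of homeomorphisms in the $W^{1,p}$ norm for all $1\le p<\infty$. We do not use them.

Weak limits raise a further question. In the plane they are strong limits of homeomorphisms, by theorems of Iwaniec and Onninen \cite{IO17} and of De Philippis and Pratelli \cite{DP20}. In three dimensions this is false for $p=2$, as Dole\v{z}alov\'a, Hencl and Mal\'y \cite{DHM23} showed by refining the dipole of Conti and De Lellis \cite{CD03}. Theorem \ref{th:main} gives the positive statement, for limits of sequences with bounded energy, when $1<p<2$.

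Approximation in energy is more delicate than approximation in norm. Lavrentiev gaps for continuous deformations were found, for other energies and boundary conditions, in \cite{FHM03,AKM24}. The relaxation theory of Conti and Dolzmann \cite{CD15} was designed to avoid the approximation problem altogether.

\subsection{Strategy of the proof and plan of the paper}
Let $u_k\rightharpoonup u$, and draw a cubical grid in $\Om$. We cannot estimate $u_k$ on the faces of the grid or inside its cubes, but we can estimate the lengths of the images of the edges. For $p<2$ the retraction onto the edges belongs to $W^{1,p}$, a fact that underlies the work of White \cite{White88} and Bethuel \cite{Bethuel91} on maps into manifolds. Everything that we cannot estimate can therefore be pushed into thin tubes, at no cost in $\int|Du|^p$. The price is that most of the body is then mapped near a set of curves, where the Jacobian is almost zero, while the thin tubes fill the deformed configuration. Most of the proof repairs this.

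On most of $\Om$ we make the map affine. In the remaining part we pull the images of the edges onto a finer grid. There they become straight segments, which we thicken, separated by tangles, which we shrink without untying them. The lengths are controlled by averaging over projections, as in \cite{FF60,HL87}. The space left empty is filled by pulling loops out of the edges and inflating them, and a matching argument decides which edge fills which region.

Making the map affine on a cube is a topological problem, since $u_k$ is close to an affine map only along curves. We solve it with a theorem of Waldhausen and with a passage to an infinite cyclic cover followed by a compression, an idea modelled on \cite{EK71}.

Section \ref{sec:tools} collects the tools, and Section \ref{sec:proof} contains the proof of Theorem \ref{th:main}. Two variants are given in Section \ref{sec:variants}. The topological statement is proved in Appendix \ref{app}.

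\section{Weak limits, elementary maps and patching}\label{sec:tools}

\subsection{Weak limits of homeomorphisms}
We use two known facts about a weak $W^{1,p}$ limit $u$, $p>1$, of homeomorphisms with positive Jacobian in dimension three. Its Jacobian is nonnegative a.e.\ \cite{HO18}. If its Jacobian is positive a.e., then $u$ is one-to-one a.e.\ \cite{BHZ24}. The following consequence is standard; compare \cite{BHMR24,CDH25}.

\begin{lemma}\label{le:limit}
Let $u_k\in\cH_p$ have bounded energy, and let $u_k\rightharpoonup u$ in $W^{1,p}$. Then $\det Du>0$ a.e., $u$ is one-to-one a.e., $E_p(u)\le\liminf E_p(u_k)$, and
\begin{equation}\label{eq:volume}
\int_\Om\varphi(u)\det Du\dd x=\int_{b(\Om)}\varphi\dd y\qquad\text{for every Borel }\varphi\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Along a subsequence that realises the lower limit, $\det Du_k\rightharpoonup\vartheta$ in $L^\beta$. By convexity $\int H(\vartheta)\le\liminf\int H(\det Du_k)$, so $\vartheta>0$ a.e. Condition (N) gives \eqref{eq:volume} for $u_k$. In the limit we get \eqref{eq:volume} with $\vartheta$ in place of $\det Du$. Hence preimages of null sets under $u$ are null, and the area formula shows that $\det Du\ne0$ a.e. By the two facts above, $\det Du>0$ and $u$ is one-to-one a.e. The area formula now yields $\vartheta=\det Du$.
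\end{proof}

\subsection{Elementary maps}\label{ss:elementary}
We call a compactly supported homeomorphism $T$ of $\R^3$ \emph{elementary} if the maps $T_t=(1-t)\id+tT$, $0\le t\le1$, are uniformly bi-Lipschitz.

\begin{lemma}\label{le:smooth}
Let $w$ be a finite composition of elementary maps and smooth diffeomorphisms, all with compact support in $\tOm$. Then there are uniformly bi-Lipschitz smooth diffeomorphisms $w_j$ with compact support in $\tOm$ such that $w_j\to w$ uniformly and $Dw_j\to Dw$ in measure.
\end{lemma}

\begin{proof}
The conclusion is stable under composition, by Lusin's theorem and the uniform bi-Lipschitz bounds. For $N$ large, an elementary map is the composition of the maps $T_{(i+1)/N}\circ T_{i/N}^{-1}=\id+\varphi_i$, where $\varphi_i$ is $\frac12$-Lipschitz. It suffices to mollify the $\varphi_i$.
\end{proof}

A \emph{grid} of mesh $h$ is the union $G$ of the edges of a translate of the lattice $h\Z^3$. To the edge $e=\{0\}\times[-h/2,h/2]$ we attach the octahedron $O_e=\{|x'|_\infty+|x_3|\le h/2\}$, and similarly for the other edges. These octahedra tile $\R^3$. On $O_e$ we use the coordinates $a\in[-h/2,h/2]$ and $\omega\in[-1,1]^2$ given by
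\[
x=\big(\tfrac h2\,\omega,\ (1-\tau)a\big),\qquad \tau=|\omega|_\infty .
\]
We regard $a$ as a point of $G$. The set $\{\tau=1\}$ is the dual grid. We have
\begin{equation}\label{eq:coord}
\dd x=\tfrac{h^2}{4}(1-\tau)\dd\omega\dd a,\qquad |Da|\le\frac{C}{1-\tau},\qquad \int_{O_e}\frac{\dd x}{(1-\tau)^p}\le Ch^3 .
\end{equation}
The last inequality holds because $p<2$. We shall use four kinds of maps. They are elementary, because each moves points monotonically along a family of segments and the maps $T_t$ have the same form.

A \emph{sliding} is a map $(a,\omega)\mapsto(\sigma(a,\tau),\omega)$ on finitely many octahedra, and the identity elsewhere. Here $\sigma$ is Lipschitz, fixes the ends of the edge, and has $\partial_a\sigma$ bounded below by a positive constant.

Let $\theta\in(0,1)$, and let $\delta:G\to(0,1]$ be continuous, piecewise affine, and equal to $1$ outside a bounded set. The \emph{retraction} $R_{\delta,\theta}$ keeps $a$ and $\omega/\tau$. It replaces $\tau$ by the continuous function that equals $\delta(a)\tau$ on $[0,1-\theta]$, is affine on $[1-\theta,1]$, and fixes $1$.

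Let $Z$ be a compact convex set containing a ball $B(z,\diam Z/C)$, and let $\e\in(0,1)$. The \emph{collapse} of $Z$ is the homothety of centre $z$ and ratio $\e$ on $Z$, is the identity outside $z+\frac32(Z-z)$, and is affine on the radial segments in between. Its derivative is bounded by $C$. The inverse of its derivative at $y$ is bounded both by $C/\e$ and by $C(1+\diam Z/\dist(y,Z))$.

The fourth kind of map removes almost all the volume from a given set.

\begin{lemma}\label{le:squeeze}
Let $P$ be a cube of side $\ell$, let $\Delta$ be closed, and suppose that $P\setminus\Delta$ contains a ball of radius $c\ell$. Let $m_0\in(0,1)$ and $m=\min\{1,m_0+\dist(\cdot,\Delta)/\ell\}$. There is an elementary map $\Psi$ supported in $\overline P$ such that
\[
|D\Psi|\le C,\qquad m/C\le\det D\Psi\le Cm\qquad\text{a.e.\ in }P,
\]
where $C$ depends only on $c$. If $m=1$ on $P$, then $\Psi=\id$.
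\end{lemma}

\begin{proof}
Centre the ball at the origin. For $z\in\partial P$ and $t\in[0,1]$ put
\[
M(t,z)=\int_0^tm(sz)\dd s,\qquad \Psi(tz)=\frac{M(t,z)}{M(1,z)}\,z .
\]
Then $t/C\le M(t,z)\le t$, and $M(t,\cdot)$ is $t/\ell$-Lipschitz. This gives $|D\Psi|\le C$. Moreover $\det D\Psi(tz)=m(tz)\,M(t,z)^2\,t^{-2}M(1,z)^{-3}$.
\end{proof}

\subsection{Patching a homeomorphism on a cube}
Let $Q=[0,n]^3$ with $n$ a positive integer. Divide $\partial Q$ into unit squares and call their centres \emph{feet}. The \emph{leg} at a foot $c$ is the segment of length $1$ centred at $c$ and normal to $\partial Q$. Let $U_t$ be the set of points whose distance to $\partial Q$ in the supremum norm is less than $t$. We write $\Sph^3=\R^3\cup\{\infty\}$, and ``near'' means ``on a neighbourhood of''.

\begin{proposition}\label{pr:patch}
There is a connected finite union of segments $K\subset[-1,n+1]^3$, containing the legs and the centre of $Q$, with the following property. For every $\kappa\in(0,\frac1{100})$ there is $\e_*>0$ such that the following holds. Let $\Lambda\subset\Sph^3$ be compact and connected, with $\Lambda\cap U_{1/4}$ nonempty and contained in the legs. Let $g$ be a homeomorphism of $\Sph^3$ such that
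\[
|g(x)-x|\le\e_*\ \text{ on }K,\qquad g(\Lambda\setminus U_{1/4})\cap U_{1/5}=\emptyset .
\]
Then there is a homeomorphism $g'$ of $\Sph^3$ such that
\begin{enumerate}[\rm(i)]
\item $g'=\id$ near $Q$;
\item $g'=g$ near every point of $\Lambda$ whose distance to $Q$ is at least $\kappa$;
\item for each foot $c$, the part of its leg within distance $\kappa$ of $c$ is mapped into $B(c,4\kappa)$.
\end{enumerate}
\end{proposition}

No closeness is assumed away from $K$. The proof is in Appendix \ref{app}. We shall also use the smoothing theorem of Moise and Munkres \cite{Moise77,Munkres60}: if a compactly supported homeomorphism of $\R^3$ is a smooth diffeomorphism near a closed set, then it is a uniform limit of smooth diffeomorphisms that agree with it near that set.

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

For $\det F>0$ put
\[
W_0(F)=1+|F|^p+(\det F)^\beta+|\log\det F| .
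\]
We prove the following result, and deduce Theorem \ref{th:main} from it at the end of the section.

\begin{theorem}\label{th:core}
Let $1<p<2$, and let $X_0\subset\tOm$ be the closure of a smooth bounded domain. Let $u_k\in W^{1,p}_{\rm loc}$ be homeomorphisms of $\R^3$ supported in $X_0$, with $\det Du_k>0$ a.e.\ and $u_k\rightharpoonup u$ in $W^{1,p}_{\rm loc}$. Suppose that $J:=\det Du>0$ a.e., that $W_0(Du)\in L^1_{\rm loc}$, that $u$ is one-to-one a.e., and that
\begin{equation}\label{eq:volume2}
\int_{\R^3}\varphi(u)J\dd x=\int_{\R^3}\varphi\dd y\qquad\text{for every Borel }\varphi\ge0 .
\end{equation}
Then there are smooth diffeomorphisms $w_j$ with compact support in $\tOm$ such that $Dw_j\to Du$ in measure and $W_0(Dw_j)\to W_0(Du)$ in $L^1(\tOm)$.
\end{theorem}

\begin{proof}
Fix smooth domains with $X_0\subset X_1\Subset X_2\Subset\tOm$. By the biting lemma, after passing to a subsequence we can write $|Du_k|=\zeta_k+\zeta_k'$ on $\tOm$, where both terms are nonnegative, $(\zeta_k^p)$ is equi-integrable and $\zeta_k'\to0$ in $L^1$. Choose an increasing convex function $\Theta$ with $\Theta(0)=0$, $\Theta(2t)\le C\Theta(t)$ and $\Theta(t)/t\to\infty$, such that
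\[
\int_{\tOm}\Theta(W_0(Du))+\sup_k\int_{\tOm}\Theta(\zeta_k^p)<\infty .
\]

The construction has the following parameters, chosen in this order: a large integer $\lambda$, an integer $n$, a mesh $h$, an index $k$, and finally $\e>0$. Constants $C$ depend on none of them, and constants $C_\lambda$ may depend on $\lambda$ only. We write $o(1)$ for a quantity that tends to zero as $\lambda\to\infty$, and we take $n=n(\lambda)$ so large that $C_\lambda/n=o(1)$ for each of the finitely many constants $C_\lambda$ below. We set
\[
\kappa=\lambda^{-8},\qquad \eta=\lambda^{-6}h .
\]
By Lemma \ref{le:smooth} and Scheff\'e's lemma, it suffices to find a composition $w$ of elementary maps and diffeomorphisms, supported in $\tOm$, such that $Dw\to Du$ in measure as $\lambda\to\infty$ and
\begin{equation}\label{eq:goal}
\int_{\tOm}W_0(Dw)\le\int_{\tOm}W_0(Du)+o(1).
\end{equation}

\medskip
\textbf{Step 1: cells in the deformed configuration.}

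Let $\xi$ be uniformly distributed in $[0,nh]^3$. The \emph{blocks} are the cubes of the lattice $\xi+nh\Z^3$, and $X$ is the union of the blocks that meet $X_2$. Divide each block into cubes of side $h$, and let $G$ be the grid whose vertices are the centres of these cubes. We use precise representatives, so that almost surely $u$ and the $u_k$ are absolutely continuous on all segments considered below.

Let $\nu(B)=|u^{-1}(B)|$. By \eqref{eq:volume2}, $\nu$ has the positive density $(1/J)\circ u^{-1}$. Consider the dyadic cubes $2^jh(i+[0,1)^3)$ with $j\ge0$ and $i\in\Z^3$. Call such a cube \emph{light} if its $\nu$-measure is less than $h^3$. The \emph{cells} are the maximal elements of the family formed by the dyadic cubes of side $h$ and the parents of light cubes. The cells tile $\R^3$, and no cell is light. Their sides $\ell_P$ tend to zero uniformly as $h\to0$. A cell that does not meet $X_0$ has side $h$.

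If $P'$ is light, then $|P'|=\int_{u^{-1}(P')}J$. Jensen's inequality and the monotonicity of $s\mapsto s\,\Theta((|P'|/s)^\beta)$ give
\begin{equation}\label{eq:jensen}
h^3\,\Theta\big((|P'|/h^3)^\beta\big)\le\int_{u^{-1}(P')}\Theta(J^\beta).
\end{equation}

We now give each cell its own vertex. For a cell $P$ and a dyadic cube $z$ of side $h$, consider the number $|z\cap u^{-1}(P)|/\nu(P)$. These numbers form a matrix with row sums $1$ and column sums at most $1$, which is the identity outside a finite block. By the Birkhoff--von Neumann theorem it is a convex combination of matrices of injections. So there is a random injection $P\mapsto z(P)$, independent of $\xi$, with
\begin{equation}\label{eq:match}
\mathbb P\big(z(P)=z\big)\le h^{-3}\,|z\cap u^{-1}(P)| .
\end{equation}
Let $x_P$ be the vertex of $G$ in $z(P)$, and let $d_P=\dist(u(x_P),P)$. Join $u(x_P)$ to the centre of $P$ by a path of length at most $C(\ell_P+d_P)$. We take the path in $X_1$ if $P$ meets $X_0$, and in $P$ otherwise. Let $\widehat P$ be the union of $P$ and this path. Finally put
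\[
\mathcal S=h^3\sum_P\Theta\Big(\big(\tfrac{\ell_P}h\big)^{3\beta}+\big(\tfrac{d_P}h\big)^p\Big)+h^3\sum_e\Theta\Big(\Big(\fint_e\zeta_k\Big)^p\Big)+h^{-p}\sum_x\int_{B(x,h)}|u-u(x)|^p ,
\]
where the sums run over the cells that meet $\tOm$ and over the edges and vertices of $G$ in $\tOm$. Then
\begin{equation}\label{eq:S}
\EE\,\mathcal S\le C .
\end{equation}
Indeed, the terms with $\ell_P$ are controlled by \eqref{eq:jensen}. By \eqref{eq:match}, the expectation of the terms with $d_P$ is at most
\[
C\sum_z\int_z\fint_z\Theta\big(|u(x)-u(x')|^p/h^p\big)\dd x'\dd x .
\]
This sum and the other two terms are bounded by Jensen's inequality along segments and Fubini's theorem.

\medskip
\textbf{Step 2: good blocks.}

For a block $\widehat Q$, let $Q$ be the concentric cube of side $(n-2\lambda^4)h$. Let $K_Q$ be the graph given by Proposition \ref{pr:patch} for $Q$, with $h$ as the unit of length. Fix $\e_0\in(0,\kappa)$ with $2\lambda\e_0\le\e_*$. We call the block \emph{good} if there is an affine map $A$ with $\det DA>0$ such that, with $V$ the $\lambda^2h$-neighbourhood of $A(Q)$:
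\begin{enumerate}[(G1)]
\item $|DA|+|DA^{-1}|\le\lambda$ and $\fint_{\widehat Q}\big(|Du-DA|+|W_0(Du)-W_0(DA)|\big)\le1/\lambda$;
\item $|u-A|\le\e_0h$ on $(G\cap\widehat Q)\cup K_Q$;
\item $u(G\setminus\widehat Q)$ does not meet $V$;
\item if $\widehat P$ meets $V$, then $\diam\widehat P\le\lambda^{3/2}h$.
\end{enumerate}
The \emph{cores} are the cubes $Q$ of the good blocks in $X$, each with its map $A$, and the closure of $\R^3\setminus X$, with $A=\id$. Let $\mu$ be the volume of the complement of the cores. We claim that
\begin{equation}\label{eq:mu}
\limsup_{h\to0}\EE\mu\le\big|\{x\in\tOm:|Du|+|Du^{-1}|>\lambda\}\big|+C\lambda^4/n .
\end{equation}
Here $Du^{-1}$ is the inverse matrix. In the proof of the claim $\lambda$ and $n$ are fixed, and $h\to0$.

Let $x_0\in\tOm$ satisfy $|Du(x_0)|+|Du(x_0)^{-1}|\le\lambda$. Discarding a null set, we may assume that $u$ is differentiable at $x_0$ in the $W^{1,p}$ sense, that $x_0$ is a Lebesgue point of $J$ and $W_0(Du)$, and that $y_0=u(x_0)$ is a Lebesgue point of $(1/J)\circ u^{-1}$ and $(|Du|/J)\circ u^{-1}$. Let $A$ be the tangent map at $x_0$, and consider the block that contains $x_0$. Then (G1) holds for small $h$, and by Fubini's theorem (G2) holds with probability tending to $1$.

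For fixed $M$, let $\mathcal Z=\{x:|u(x)-y_0|<2Mh,\ |u(x)-A(x)|>h\}$. The points near $x_0$ at which $|u-A|/h$ is very small are mapped onto all but $o(h^3)$ of $B(y_0,2Mh)$. Since $u$ is one-to-one a.e., $\int_{\mathcal Z}J=o(h^3)$. The choice of $y_0$ then gives
\begin{equation}\label{eq:Z}
\int_{\mathcal Z}(1+|Du|)=o(h^3).
\end{equation}
Take $M\ge10\lambda n$, so that $V\subset B(y_0,Mh/2)$. Suppose that the image of an edge or half-edge outside $\widehat Q$ meets $V$. Then this image either stays in the $h$-neighbourhood of $V$ or has length at least $h$ in it. The corresponding points belong to $\mathcal Z$, so $\int_{G\cap\mathcal Z}(1+|Du|)\dd\mathcal H^1\ge h/2$. The expectation of this integral is $o(h)$ by \eqref{eq:Z}. Thus (G3) holds with probability tending to $1$.

For (G4), consider first the cells that meet $B(y_0,Mh)$. If such a cell has a light child, the $\nu$-measure of the child is asymptotic to $(\ell_P/2)^3/J(x_0)$. Hence all these cells have $\ell_P\le4\lambda h$, and their number is bounded. By \eqref{eq:match} and \eqref{eq:Z}, with probability tending to $1$ each of their cubes $z(P)$ contains a point of $u^{-1}(P)\setminus\mathcal Z$, and moreover $|u(x_P)-A(x_P)|\le h$. In that case $\diam\widehat P\le C\lambda h\le\lambda^{3/2}h$.

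If $P$ is any other cell and $\widehat P$ meets $V$, then $\ell_P+d_P\ge Mh/C$, and $y_0$ lies within $5\lambda nh$ of $\widehat P$. The $5\lambda nh$-neighbourhood of $\widehat P$ has volume at most $C(\lambda,n)h^3\big((\ell_P/h)^3+d_P/h\big)$. By \eqref{eq:S}, the union of these neighbourhoods over all cells with $\ell_P+d_P\ge Mh/C$ has expected volume at most $C(\lambda,n)M^{1-\min\{p,\beta\}}$. Since $\nu$ is absolutely continuous, the expected measure of the set of points $x_0$ mapped into this union tends to zero as $M\to\infty$, uniformly in $h$. Integrating in $x_0$, and letting $h\to0$ and then $M\to\infty$, we obtain \eqref{eq:mu}.

The function $\log(|Du|+|Du^{-1}|)$ is integrable. We can therefore fix $h$ so small that $\EE\mu\,\log\lambda=o(1)$. Since $u_k\to u$ in $L^p$ with a bound in $W^{1,p}$, we can then fix $k$ so that, with probability at least $3/4$,
\begin{equation}\label{eq:k}
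|u_k-u|\le\e_0h\ \text{ on }G\text{ and on all the }K_Q,\qquad \int_{G\cap\tOm}\zeta_k'\dd\mathcal H^1\le h .
\end{equation}

Let $K$ be the graph of Proposition \ref{pr:patch} for the unit cube centred at the origin. Call $x$ \emph{regular} if $\det Du_k(x)>0$ and, along some sequence $r\to0$, the maps $r^{-1}(u_k(x+r\,\cdot)-u_k(x))$ converge to $Du_k(x)$ uniformly on $K$. Almost every point is regular, because
\[
\int_{\R^3}\int_K|Du_k(x+ry)-Du_k(x)|\dd\mathcal H^1(y)\dd x\to0\qquad\text{as }r\to0 .
\]
By Markov's inequality we can now fix an outcome for which \eqref{eq:k} holds, $\mathcal H^1$-almost every point of $G$ is regular, and
\begin{equation}\label{eq:outcome}
\mathcal S\le C,\qquad \mu\log\lambda=o(1).
\end{equation}

\medskip
\textbf{Step 3: making the map affine on the cores.}

Let $\Sigma$ be the union of the images of the cores under their maps $A$. By (G2) and (G3), these images are at mutual distance at least $\lambda^2h/2$. Starting from $g=u_k$, apply Proposition \ref{pr:patch} to $A^{-1}\circ g$ on each bounded core in turn. For $\Lambda$ take the union of $G$, the point $\infty$, the unbounded core, the cores already treated, and the graphs $K_Q$ of the cores still to be treated. The hypotheses follow from (G2), (G3) and \eqref{eq:k}.

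We obtain a homeomorphism $g$ that equals $A$ near each core, and equals $u_k$ near the points of $G$ at distance at least $\kappa h$ from the cores. In what follows we modify $g$ several times and keep its name.

The points at which $G$ crosses the boundary of a core, bounded or not, are called feet. There are at most $C/(nh^3)$ of them. Outside the cores, $G$ consists of whole edges and of half-edges ending at feet. We call all of these \emph{free edges}, and we call their images under $g$ \emph{strands}. There are at most $C\mu/h^3$ free edges. The arc of length $\kappa h$ next to a foot is mapped to within $4\lambda\kappa h<\eta$ of the image of the foot, and we leave these arcs out when we measure lengths. By (G2) and (G3),
\begin{equation}\label{eq:away}
\begin{gathered}
\text{a point of a strand is within }\tfrac12\lambda^{-3}h\text{ of the image of a foot,}\\
\text{or its distance to }\Sigma\text{ is at least }\tfrac14\lambda^{-5}h=\tfrac14\lambda\eta .
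\end{gathered}
\end{equation}

In each cell choose a ball $B_P$ of radius $\ell_P/20$ such that $2B_P\subset P$ and $2B_P$ is either contained in $\Sigma$ or disjoint from it. In the second case we call the cell \emph{outer}. We distinguish two cases in making this choice.

Call $P$ \emph{remote} if $\dist(\widehat P,\Sigma)\ge h$. For a remote cell we take $B_P$ concentric with $P$. Its vertex $x_P$ lies outside the cores, by (G2), so there are at most $\mu/h^3$ remote cells.

A cell that is not remote has diameter at most $\lambda^{3/2}h$, by (G4), and is close to the image of only one core. The ball exists because that image is convex or is a union of cubes of side $h$. If such a cell is outer, we redefine $x_P$ as the vertex of $G$ nearest to the preimage under $A$ of the centre of $B_P$. We redefine $d_P$ accordingly, and take as its path the segment from $u(x_P)$ to that centre. This segment has length at most $C\lambda h$ and stays at distance at least $h/(C\lambda^2)$ from $\Sigma$. There are at most $C_\lambda/(nh^3)$ such cells, and each vertex serves at most $C_\lambda$ of them.

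Let $L_e$ be $h$ plus the length of the strand of $e$. Since $\Theta$ is superlinear, \eqref{eq:k} and \eqref{eq:outcome} give
\begin{equation}\label{eq:small}
h^3\sum_{e\text{ free}}\big(\tfrac{L_e}h\big)^p+h^3\sum_{P\text{ outer}}\Big(\big(\tfrac{\ell_P}h\big)^{3\beta}+\big(\tfrac{d_P}h\big)^p\Big)=o(1).
\end{equation}
Whenever a strand becomes longer we increase $L_e$ accordingly, and we check that \eqref{eq:small} persists.

\medskip
\textbf{Step 4: moving the strands onto a fine grid.}

We compose $g$ on the left with three kinds of maps, all equal to the identity near $\Sigma$.

(a) For each outer cell choose a point $y$ uniformly in $\frac18B_P$. Almost surely it lies on no strand. A smooth diffeomorphism, radial about $y$ and supported in $B_P$, pushes the strands out of $\frac12B_P$, and its derivative on the strands is at most $C\ell_P/|\cdot-y|$. At each point, this bound has $p$-th moment at most $C$. By Minkowski's inequality the new length of the strand of $e$ has $p$-th moment at most $CL_e^p$. We fix points for which \eqref{eq:small} persists.

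(b) Let $G'$ be a random translate of the grid of mesh $\eta$. Let $\delta$ equal $1$ at the vertices of $G'$ within $3\eta$ of $\Sigma$ and $1/100$ at the other vertices, and let it be affine on the edges. Almost surely the parts of the strands at distance at least $\eta$ from $\Sigma$ miss the dual grid, and so lie in $\{\tau<1-\theta\}$ for some $\theta>0$. We compose with $R_{\delta,\theta}$, which moves points by at most $\eta$. Its derivative on the strands is at most $C/(1-\tau)$. By \eqref{eq:coord} and Minkowski's inequality we can fix $G'$ so that \eqref{eq:small} persists. We can also require that $R_{\delta,\theta}$ be smooth near the image of almost every point of the free edges. By \eqref{eq:away}, every point of a strand is now within $\lambda^{-3}h$ of the image of a foot, or within $\eta/100$ of $G'$.

(c) We now pull \emph{hairpins} out of the strands. Take a Lebesgue point of the derivative of a strand, at which this derivative is not zero. Take a smooth arc of length $L$ that leaves the strand there at an angle of at least $\pi/4$ and meets no strand again. Generic arcs avoid the strands, because these have finite length. There is a diffeomorphism, supported in a tube of small radius $t$ around the arc, that drags the initial point to the other end and has derivative at most $CL/t$. The strand has length at most $Ct$ in the tube. So its length grows by at most $CL$, and no other strand moves. We keep all hairpins within $\eta/50$ of $G'$.

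From every strand, close to the image of an end that is not a foot, we pull a hairpin of length at most $3\eta$ that runs along a whole edge of $G'$. For every outer cell $P$ we also pull a hairpin from an edge at $x_P$. It follows the path of $P$ along $G'$, goes around the balls $\frac12B_{P'}$ of the outer cells, and enters $\frac12B_P$ from below along a vertical line of $G'$. It ends at a vertex $y_P$ of $G'$ within $\eta$ of the centre of $B_P$. Its length is at most $C(\ell_P+d_P)$. For this bound, note that if (a) moved its initial point inside a ball $B_{P'}$ with $P'\ne P$, then $\ell_{P'}\le Cd_P$. An edge serves at most two remote cells, so \eqref{eq:small} persists.

At this stage we record a function that measures crowding. Let $\Gamma$ be the union of the strands, without the short arcs at the feet. Let $\ell(y)$ be the side of the cell containing $y$, and put
\[
\psi(y)=1+\frac1h\int_\Gamma\frac{\dd\mathcal H^1(y')}{(1+|y-y'|/h)^4}+\frac1{h^3}\int_{\tOm}\frac{(\ell(y')/h)^{3\beta-3}}{(1+|y-y'|/h)^4}\dd y' .
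\]
By \eqref{eq:outcome} and \eqref{eq:small}, for $y$ within $2h$ of $X$ and for all $y'$,
\begin{equation}\label{eq:psi}
\int_{\tOm}\psi\le C,\qquad \Big|\log\frac{\psi(y)}{\psi(y')}\Big|\le4\log\Big(1+\frac{|y-y'|}h\Big),\qquad \log\frac{\ell(y)}h\le C\big(1+\log\psi(y)\big).
\end{equation}

\medskip
\textbf{Step 5: beads and junctions.}

A \emph{vertex cube} is a closed cube of side $\eta/2$ centred at a vertex of $G'$. The \emph{box} of a foot is the smallest rectangular box that is a convex hull of vertex cubes and contains the ball of radius $\lambda^{-3}h$ about the image of the foot. These boxes are far apart compared with their size, and near each of them $\Sigma$ is a half-space.

Consider an edge $\{0\}\times[0,\eta]$ of $G'$ that is not inside a box, and suppose that the strands have total length $L>0$ in its \emph{column} $[-\eta/8,\eta/8]^2\times[\eta/4,3\eta/4]$. Put $N=\lceil4L/\eta\rceil$. Let $n_e(s)$ be the number of points of the strand of $e$ at height $s$ in the column. Then $\int\sum_en_e(s)\dd s\le L$. For almost every $s$, each of these points is the image of a regular point, near which $g$ is the composition of $u_k$ with a smooth diffeomorphism, and at which the strand has a derivative that is not horizontal. The heights with these properties and with $\sum_en_e(s)\le N$ form a set of measure at least $\eta/4$. Choose $N$ heights $s_i$ in this set, uniformly and independently, and do so independently in all columns. The cross-sections at these heights are the \emph{walls}. The quantity
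\begin{equation}\label{eq:snapped}
\sum_{\text{columns}}\ \frac\eta N\sum_{i=1}^Nn_e(s_i)
\end{equation}
is a sum of independent variables with values in $[0,\eta]$, and its mean is at most $4L_e$. Its second moment is therefore at most $CL_e^2$. We fix distinct walls, and increase $L_e$, so that $L_e$ bounds \eqref{eq:snapped} and \eqref{eq:small} persists.

Next we make $g$ smooth without creating new crossings. Let $x$ be one of the finitely many points of $G$ mapped into a wall, and let $A$ be the tangent map of $g$ at $x$. Apply Proposition \ref{pr:patch} to $A^{-1}\circ g$ on a tiny cube centred at $x$, taken as the unit cube. For $\Lambda$ take the union of $G$, $\infty$, the cores and the tiny cubes already treated. The first hypothesis holds for suitable arbitrarily small cubes because $x$ is regular. The second holds because $g$ is injective and is differentiable at $x$ along the edge. If the parameter in the proposition is small enough, the two short arcs in (iii) are mapped off the wall. Thus $g$ becomes affine near all crossing points, and the crossings are unchanged. By the smoothing theorem we can now replace $g$ by a nearby smooth diffeomorphism that agrees with it near the cores and the tiny cubes. It has the same crossings.

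In each column put $t=\eta/(4N-2)$, and cut $[\eta/4,3\eta/4]$ into consecutive intervals $I_1,\dots,I_{2N-1}$ of length $t$. We compose $g$ with three diffeomorphisms supported in $[-\eta/8,\eta/8]^2\times[\eta/5,4\eta/5]$. The first changes the heights of the strands monotonically, and stretches a very short interval around the $i$-th wall over a neighbourhood of $I_{2i-1}$. Over this neighbourhood the strands become at most $N$ disjoint smooth graphs. The second contracts horizontally, and brings the strands within $t/8$ of the axis over a neighbourhood of $[\eta/4,3\eta/4]$. The third is given by isotopy extension in the horizontal discs of radius $t/8$. Near each $I_{2i-1}$, it turns the graphs into vertical segments at mutual distance at least $t/(4N)$ in the supremum norm. We call the segments over the intervals $I_{2i-1}$ \emph{thin beads}. Every strand has a thin bead, thanks to its short hairpin. By \eqref{eq:snapped}, the thin beads of $e$ have total length at most $L_e$.

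For an outer cell $P$, the only strand in $\frac14B_P$ is the hairpin that ends in the vertex cube of $y_P$. Take a horizontal square with a corner at $y_P$ and with sides in $G'$ of length about $\ell_P/500$. An isotopy supported near the square and that vertex cube pulls the tip of the hairpin across the square, so that the strand runs once around its boundary. The four parts of this boundary between the vertex cubes at the corners are the \emph{fat beads} of $P$.

The rest of each strand consists of arcs. Apart from its ends, each arc lies in the interior of a set of one of three kinds:
\begin{enumerate}[(1)]
\item a cube of side $t$ centred on the axis of a column, over an interval $I_{2i}$;
\item a vertex cube outside the boxes;
\item the closure of the part of a box outside $\Sigma$.
\end{enumerate}
The sets that contain such an arc are the \emph{junctions}. They are convex and have bounded eccentricity. The beads meet them only at their ends, and at right angles. We know nothing about the arcs inside the junctions.

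Each free edge is thus divided into \emph{bead intervals} and \emph{junction intervals}. By the uniqueness of tubular neighbourhoods, we can compose $g$ on the right with a diffeomorphism that preserves $G$ and all these intervals, so that near each bead interval
\begin{equation}\label{eq:product}
g(x',x_3)=(x',s(x_3)),\qquad s\text{ affine}.
\end{equation}
Here we use positively oriented Cartesian coordinates whose third axes are the edge and the bead.

\medskip
\textbf{Step 6: definition of $w$.}

We assign a radius to each bead. For a thin bead of $e$ it is the constant $r=\min\{t/(20N),h^2/L_e\}$. For a fat bead it is a smooth function $r(s)$ with $|r'|\le1$, lying between $1/40$ and $1/20$ of the sum of $\eta$ and the distance from $s$ to the ends of the bead. The tubes $\{|y'|_\infty\le2r\}$ around the beads are disjoint.

Let $\delta_0>0$ be small. Let $\Xi$ be a sliding of $G$ that does not move the coordinate $a$ on the cores, is $O(\delta_0)$-close to the identity, and is given near the bead intervals by $\sigma(a,\tau)=a/(1-\min\{\tau,\delta_0\})$. For a bead interval $I$, it maps $\{a\in I,\ \tau\le\delta_0\}$ onto the straight tube $\{x_3\in I,\ |x'|_\infty\le\delta_0h/2\}$. We fix $\delta_0$ so small that \eqref{eq:product} holds on these tubes, and that $g\circ\Xi$ maps $\{a\in I,\ \tau\le\delta_0\}$ into a junction whenever $I$ is a junction interval. This is possible by continuity, by \eqref{eq:product} at the ends of the beads, and because $g=A$ near the feet.

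Let $T$ be a smooth diffeomorphism that preserves the coordinate $s$ along each bead and dilates the cross-section $\{|y'|_\infty\le\delta_0h/2\}$ linearly onto $\{|y'|_\infty\le r\}$. We support it in the tubes of radius $2r$, slightly prolonged into the junctions. Then $T$ preserves each junction.

From now on $C_*$ denotes constants that may depend on everything fixed so far. Let $\e>0$ be small, and put $\theta=\e^q$ with $q=3/(2-p)$. We define three more maps.

The map $S$ is a sliding whose function $\sigma$ is independent of $\tau$, piecewise affine, and the identity on the cores. On each free edge, the preimages under $\sigma$ of the junction intervals have equal lengths, with sum $\e h$. The preimages of the bead intervals share the rest, as follows. The thin beads together get at least $h/10$, in proportion to their lengths. Each fat bead of a remote cell gets at least $h/100$, and each other fat bead gets at least $h/C_\lambda$.

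The map $R$ is the retraction $R_{\delta,\theta}$ of $G$. Here $\delta=\delta_0$ on the free edges, $\delta=1$ at the points of the cores at distance at least $\kappa h$ from the feet, and $\delta$ is affine in between.

The map $\Pi$ is obtained by collapsing, with ratio $\e$, first the junctions of kind (1), then those of kind (2), and then those of kind (3). Collapses of the same kind have disjoint supports. The distance from the support of a collapse to the junctions of a later kind is at least a fixed fraction of its diameter. Hence $|D\Pi|\le C$ everywhere, $|D\Pi|\le C\e$ on the junctions, and
\begin{equation}\label{eq:Pi}
|(D\Pi(y))^{-1}|\le C\big(1+h/\dist(y,\text{junctions})\big)^3 .
\end{equation}

Put
\[
f=\Pi\circ T\circ g\circ\Xi\circ R\circ S,
\]
and let $Y$ be the closure of
\[
\{\sigma(a)\text{ lies in a junction interval}\}\cup\{\tau>1-\theta,\ \delta(a)<1\}.
\]
Then $|Y|\le C_*\e$. There is $q'\ge q$, depending only on $p$, such that $f$ and $f^{-1}$ are $\e^{-q'}$-Lipschitz for small $\e$.

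Every cell contains a ball of radius $\ell_P/C$ disjoint from $f(Y)$. For an outer cell it lies in the middle of a thickened fat bead. For any other cell it is $B_P$. In each cell we apply Lemma \ref{le:squeeze} with $\Delta=f(Y)$ and $m_0=\e^{3q'}$. We call the resulting map $\Psi$, and set
\[
w=\Psi\circ f .
\]
All the factors of $w$ are elementary or smooth, and are supported in $\tOm$. Moreover,
\begin{equation}\label{eq:w}
|Dw|\le C|Df|,\qquad C^{-1}m(f)\det Df\le\det Dw\le C\,m(f)\det Df .
\end{equation}

\medskip
\textbf{Step 7: the energy of $w$.}

The space is covered by $Y$, by the cores, and by the \emph{bead regions} $\{\sigma(a)\in I,\ \tau<1-\theta\}$, where $I$ is a bead interval.

\smallskip
\noindent\emph{Energy in $Y$.} Here $m(f)=m_0$, so $\e^{6q'}/C\le\det Dw\le C$. Where $\tau<1-\theta$, the derivative of $R\circ S$ is at most $C_*\e^{-1}(1-\tau)^{-1}$, and $\Pi$ is evaluated in a junction. Thus $|Dw|\le C_*/(1-\tau)$ there. The rest of $Y$ has measure at most $C_*\theta^2$, and on it $|Dw|\le C_*/(\e\theta)$. By \eqref{eq:coord},
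\[
\int_YW_0(Dw)\le C_*\big(\e|\log\e|+\theta^{2-p}\e^{-p}\big)=C_*\big(\e|\log\e|+\e^{3-p}\big).
\]
We fix $\e$ so that this is $o(1)$. The remaining estimates are uniform in $\e$ and $\delta_0$.

\smallskip
\noindent\emph{Energy in the cores.} By (G4), $w=A$ at the points of a core whose distance to its boundary exceeds $C_\lambda h$. Consider the remaining layer, without $Y$. There $f=\Pi\circ A\circ R$. Where $\delta(a)=1$, both $|Df|$ and $\det Df$ are at most $C_\lambda$. Where $\delta(a)<1$, they are at most $C_\lambda/(1-\tau)$. In the second case we reach $Y$ by increasing $\tau$, so $m(f)\le C_\lambda(1-\tau)$. In both cases $\det Dw\le C_\lambda$.

For the lower bound put $\rho=\min\{1,\dist(\cdot,Y)/h\}$. The boundary of the core is contained in $Y$, and $R$ does not decrease the distance to it. Where $\delta(a)<1$ we have $\delta(a)\ge\rho/C$ and $1-\tau\ge\rho/C$. With \eqref{eq:Pi}, this gives $|(Df)^{-1}|\le C_\lambda\rho^{-C}$. Applying this bound on the ball $B(x,\rho(x)h/2)$, we get $\dist(f(x),f(Y))\ge h\rho(x)^C/C_\lambda$. Hence $\det Dw\ge\rho^C/C_\lambda$. In each octahedron, the part of $\partial Y$ in the core lies in a bounded number of planes. So the mean of $|\log\rho|$ over each cube of side $h$ of the layer, with $Y$ left out, is at most $C$. Altogether, the layers contribute at most $C_\lambda h^3$ times the number of feet, which is at most $C_\lambda/n=o(1)$.

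\smallskip
\noindent\emph{Energy in the bead regions.} On a bead region, $f$ is the composition of $\Pi$ with
\[
f_0(a,\omega)=(r(s)\,\omega,\ s),
\]
where $s$ is an affine function of $a$ with slope $v$. We have
\[
|Df_0|\le C\,\frac{v+r/h}{1-\tau},\qquad \det Df_0=\frac{4vr^2}{h^2(1-\tau)},\qquad m(f)\le C(1-\tau).
\]
The last bound holds because $r$ does not exceed the side of the cell in which the point lies.

For a thin bead of $e$ we have $t/h\le v\le10L_e/h$ and $r\le h^2/L_e$. By \eqref{eq:w},
\[
|Dw|\le\frac{CL_e}{h(1-\tau)},\qquad \det Dw\le C .
\]
For a fat bead of a remote cell $P$, the slope $v$ is comparable to $\ell_P/h$, and
\[
|Dw|\le\frac{C\ell_P}{h(1-\tau)},\qquad \det Dw\le C(\ell_P/h)^3 .
\]
For the other fat beads the same bounds hold with $C_\lambda$. By \eqref{eq:coord} and \eqref{eq:small}, the integral of $1+|Dw|^p+(\det Dw)^\beta$ over all bead regions is $o(1)$.

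It remains to estimate $\log^+(1/\det Dw)$. At a point of a bead region, let $\varrho$ be the least of $h$, $r(1-\theta-\tau)$, and the distance from $s$ to the ends of the bead. The image of the region under $f_0$ contains the ball of radius $\varrho/C$ about the image of the point, and does not meet the interior of any junction. By \eqref{eq:Pi},
\[
\det D\Pi(f_0)\ge C^{-1}(\varrho/h)^9,\qquad \dist(f,f(Y))\ge C^{-1}h\,(\varrho/h)^4 .
\]
Therefore the mean of $\log^+(1/\det Dw)$ over a bead region of $e$ is at most
\begin{equation}\label{eq:log}
C\big(\log\lambda+\log N+\log(L_e/h)+\log(\ell/h)\big).
\end{equation}
Here $\ell$ is the largest side of a cell within $h$ of the bead, and $N=1$ for a fat bead.

Let $y$ be a point of the bead. We have $N\le C\lambda^6\psi(y)$, and \eqref{eq:psi} bounds $\log(\ell/h)$ by $C(1+\log\psi(y))$. Let $x_e$ be an end of $e$ that is not a foot. Step 4(a) moved each point within its own cell, so $y$ lies within $CL_e$ of the cell containing $u_k(x_e)$. We use \eqref{eq:psi} to pass from $y$ to that cell, across the cell to $u_k(x_e)$, and from there to $u(x)$. This shows that, for almost every $x\in O_e$, the quantity \eqref{eq:log} is at most
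\[
C\Big(\log\lambda+\frac{L_e}h+\frac{|u(x)-u(x_e)|}h+\log\psi(u(x))\Big).
\]
We integrate this over the union $O$ of the octahedra of the free edges, for which $|O|\le C\mu$. The first three terms contribute $o(1)$, by \eqref{eq:outcome}, \eqref{eq:small} and H\"older's inequality. For the last term, Jensen's inequality, \eqref{eq:volume2} and \eqref{eq:psi} give
\[
\int_O\log\psi(u)\le\int_O|\log J|+\int_O\log\big(1+\psi(u)J\big)\le\int_O|\log J|+|O|\log\Big(1+\frac C{|O|}\Big)=o(1).
\]

\smallskip
We have shown that $w=A$ on each core, apart from a set of total measure $o(1)$. We have also shown that the integral of $W_0(Dw)$ over this set and over the complement of the cores is $o(1)$. By (G1), $Dw\to Du$ in measure and \eqref{eq:goal} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $u_k\rightharpoonup u$ be as in the definition of $\bH_p$. Extend $\hat u_k=b^{-1}\circ u_k$ and $\hat u=b^{-1}\circ u$ by the identity. The chain rule applies to these compositions, since preimages of null sets under $u_k$ and $u$ are null. Note that $W_0(AFB)\le CW_0(F)$ when $A$ and $B$ range over a compact set of matrices with positive determinant.

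Let $\phi_t$ be the flow of a compactly supported smooth vector field that points into $\tOm$ along $\partial\tOm$. By Lemma \ref{le:limit}, Theorem \ref{th:core} applies to $\phi_t\circ\hat u\circ\phi_t^{-1}$ for each $t>0$. As $t\to0$, the gradients of these maps converge in measure to $D\hat u$, and the values of $W_0$ on them are equi-integrable. A diagonal argument gives diffeomorphisms $w_j$, compactly supported in $\tOm$, such that $Dw_j\to D\hat u$ in measure and $W_0(Dw_j)$ is equi-integrable on $\Om$. In particular $w_j\to\hat u$ in $W^{1,p}$.

Put $u^j=b\circ w_j$. Since $\int|\log\det Dw_j|$ is bounded, $|w_j^{-1}(B)|\to0$ uniformly in $j$ as $|B|\to0$. Lusin's theorem then shows that $Db(w_j)\to Db(\hat u)$ in measure. Hence $Du^j\to Du$ in measure, and $W_0(Du^j)\le CW_0(Dw_j)$ is equi-integrable. All the stated convergences follow from Vitali's theorem.

Since $\cD\subset\cH_p\subset\bH_p$, the three infima in \eqref{eq:nogap} agree. By Lemma \ref{le:limit}, a weak limit of a minimising sequence in $\cD$ is a minimiser in $\bH_p$.
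\end{proof}

\section{Variants of Theorem \ref{th:main}}\label{sec:variants}

\subsection{General stored energies}
The approximating sequence depends on the energy only through its growth. No convexity is therefore needed to exclude a gap.

\begin{theorem}\label{th:general}
Let $1<p<2$. Let $W(x,y,F)$ be a Carath\'eodory function, defined for $\det F>0$, with $|W(x,y,F)|\le CW_0(F)$. Then $\int_\Om W(x,u,Du)\dd x$ has the same infimum on $\cD$, on $\cH_p$ and on $\bH_p$.
\end{theorem}

\begin{proof}
Along the sequence of Theorem \ref{th:main}, the integrands converge in measure and are equi-integrable.
\end{proof}

\subsection{Approaching the neo-Hookean exponent}
The gap \eqref{eq:gap} can be detected without leaving the class $\cD$. Write $I(p)=\inf_\cD E_p$.

\begin{theorem}\label{th:jump}
Assume \eqref{eq:H}. For all boundary data,
\[
\limsup_{p\uparrow2}I(p)\le\inf_{\bH_2}E_2 .
\]
If $\beta<3/2$ and $\gamma<2\pi$, there are data $\Om$, $\tOm$, $b$ for which $\limsup_{p\uparrow2}I(p)\le I(2)-\gamma$.
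\end{theorem}

\begin{proof}
Let $u\in\bH_2$. Then $u\in\bH_p$ for $1<p<2$, so $I(p)\le E_p(u)$ by Theorem \ref{th:main}. Moreover $E_p(u)\to E_2(u)$ as $p\uparrow2$. This proves the first claim. For the second, \cite[Theorem 4.2]{BHMR26} provides data with $\inf_{\cH_2}E_2\ge\inf_{\bH_2}E_2+\gamma$, and $I(2)\ge\inf_{\cH_2}E_2$.
\end{proof}

\appendix

\section{Proof of the patching result}\label{app}

We use two classical theorems. In dimension three they hold for locally flat topological embeddings, since these are tame \cite{Moise77}.

The first is the generalised Schoenflies theorem: a locally flat $2$-sphere in $\R^3$ bounds a closed $3$-ball \cite{Brown60,Brown62}.

The second concerns a closed orientable surface $S$ of positive genus and a manifold $M$ homeomorphic to $S\times\R$. If two locally flat embeddings $S\to M$ are homotopic, and are homotopy equivalences, then they differ by a compactly supported homeomorphism of $M$. Indeed, their images are ambient isotopic by Waldhausen's theorem \cite[Corollary 5.5]{Waldhausen68}, and homotopic homeomorphisms of $S$ are isotopic \cite{Epstein66}.

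\begin{proof}[Proof of Proposition \ref{pr:patch}]
In this proof, neighbourhoods of a given radius are taken in the supremum norm.

\medskip
\textbf{Step 1: the graph $K$.}

Let $\Gamma_1$ be the union of the sides of the unit squares of $\partial Q$. Let $N$ be its closed $\frac1{10}$-neighbourhood, and let $S=\partial N$. Let $\Gamma_2$ be the union of the legs, the segments from their inner ends to the centre of $Q$, and a polygonal tree in the boundary of $[-\frac12,n+\frac12]^3$ that contains their outer ends. The two sides of $S$ in $\Sph^3$ are handlebodies with spines $\Gamma_1$ and $\Gamma_2$. Hence $\Sph^3\setminus(\Gamma_1\cup\Gamma_2)$ is homeomorphic to $S\times\R$, with $S$ as a level.

Let $K$ consist of $\Gamma_1$, $\Gamma_2$, the edges of a triangulation of $S$, and segments that connect them. We replace $\Lambda$ by $\Lambda\cup\Gamma_2$. For $\e_*<\kappa/2$, the hypotheses still hold.

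\medskip
\textbf{Step 2: making $g$ the identity near $\Gamma_1$.}

The manifold $M=\Sph^3\setminus g(\Gamma_1\cup\Gamma_2)$ is homeomorphic to $S\times\R$, and it contains $S$. On the edges of the triangulation, the linear homotopy between $g|_S$ and the inclusion stays in $M$. Since $\pi_2(M)=0$, it extends over the triangles. By the second theorem above, there is a homeomorphism $g_1$ of $\Sph^3$ that equals $g$ near $\Gamma_1\cup\Gamma_2$ and is the identity on $S$. It maps $N$ onto $N$, because $g(\Gamma_1)\subset N$.

Let $\phi$ equal $g_1$ on $N$ and the identity elsewhere. Since $g(\Lambda)$ does not meet $N$, the map $\phi^{-1}\circ g$ equals $g$ near $\Lambda$. It is the identity near $\Gamma_1$. We conjugate it by a homeomorphism supported in $N$ that enlarges a thin neighbourhood of $\Gamma_1$. In this way we may assume, without changing $g$ near $\Lambda$, that $g=\id$ on the closed $\frac1{20}$-neighbourhood $N'$ of $\Gamma_1$.

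\medskip
\textbf{Step 3: making $g$ the identity near one square.}

We treat the unit squares one at a time. Let $N''$ be the union of $N'$ and of the slabs, defined below, on which $g$ has already been made the identity. Fix a square, and let $V$ be the complement in $\Sph^3$ of the open $\frac1{20}$-neighbourhood of its boundary. This is a solid torus. The map $g$ preserves $V$ and is the identity on $\partial V$.

Take a cycle of $\Gamma_2$ through the leg of the square. It is unknotted and crosses the square once. With $\Delta=[-\frac9{20},\frac9{20}]^2$, we can therefore identify $V$ with $\Delta\times\R/\Z$ in such a way that this cycle is $\{0\}\times\R/\Z$. We can also arrange that, for $|s|\le\frac1{20}$, the coordinates $(x',s)$ are Cartesian coordinates centred at the foot.

Let $\tilde g$ be the lift of $g$ to $\Delta\times\R$ that is the identity on $\partial\Delta\times\R$. It commutes with integer translations, so it changes $s$ by less than some number $B$. It is the identity on the lift of $N''\cap V$, because every component of this set meets $\partial V$.

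Let $\alpha=\{0\}\times(-\kappa,\kappa)$. The set $\Lambda\setminus\alpha$ is connected, and it lifts to a set $\widetilde\Lambda\subset\Delta\times[\kappa,1-\kappa]$. Its image under $g$ avoids $\Delta\times[-\kappa/2,\kappa/2]$. Hence
\begin{equation}\label{eq:period}
\tilde g(\widetilde\Lambda)\subset\Delta\times(j+\kappa/2,\ j+1-\kappa/2)
\end{equation}
for some integer $j$. We claim that $j=0$. The boundary of a square on the opposite face of $Q$ is linked with a cycle of $\Gamma_2\setminus\alpha$. The lifts of these two curves to $\Delta\times(0,1)$ are linked, and so are their images under $\tilde g$. The first lift is fixed by $\tilde g$. If $j\ne0$, the two images would be separated by a cross-section, which is impossible.

From \eqref{eq:period}, periodicity, and the closeness of $g$ to the identity on the leg, we obtain
\begin{equation}\label{eq:rays}
\tilde g\big(\{0\}\times[1-\kappa,\infty)\big)\subset\{s>1-2\kappa\},\qquad \tilde g\big(\{0\}\times(-\infty,\kappa]\big)\subset\{s<2\kappa\}.
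\end{equation}

Put $L=B+2$ and $L'=L+B$. By the Schoenflies theorem, the part of $\Delta\times\R$ between $\tilde g(\Delta\times\{L\})$ and $\Delta\times\{L'\}$ is a ball, and likewise at the other end. A homeomorphism between the boundaries of two balls extends to the balls. So there is a homeomorphism $\hat g$ of $\Delta\times[-L',L']$ that is the identity on the boundary and equals $\tilde g$ on $\Delta\times[-L,L]$. It maps $\{s\ge L\}$ into $\{s>2\}$ and $\{s\le-L\}$ into $\{s<-2\}$. Thus it satisfies \eqref{eq:rays} on its domain.

Let $\chi:\Delta\times[-L',L']\to\Delta\times[\kappa/8,1-\kappa/8]$ be an increasing change of the coordinate $s$ that is the identity for $s\in[\kappa/4,1-\kappa/4]$. Define $g_2=\chi\circ\hat g\circ\chi^{-1}$ on the image of $\chi$, regarded as a subset of $V$, and $g_2=\id$ on the rest of $\Sph^3$. Then $g_2$ is the identity on $N''$ and on the \emph{slab} $\Delta\times[-\kappa/8,\kappa/8]$. By \eqref{eq:period} it equals $g$ near $\Lambda\setminus\alpha$. By \eqref{eq:rays} it maps $\overline\alpha$ into the interior of $\Delta\times[-2\kappa,2\kappa]$.

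Finally, we conjugate $g_2$ by a homeomorphism supported in $\Delta\times[-3\kappa,3\kappa]$ that preserves $s$, is the identity for $|x'|\le\kappa$, and maps $g_2(\overline\alpha)$ into $\{|x'|\le2\kappa\}$. The properties above are kept, and now $\overline\alpha$ is mapped to within $4\kappa$ of the foot. We call this map $g$ and pass to the next square. On $\Lambda$ we have changed the map only along $\alpha$, and the new image of $\alpha$ is far from the other squares. So the argument can be repeated.

\medskip
\textbf{Step 4: conclusion.}

When all the squares have been treated, $g$ is the identity near $\partial Q$, and hence preserves $Q$. Let $g'$ be the identity on $Q$ and equal to $g$ elsewhere. It satisfies (i)--(iii).
\end{proof}

\end{document}
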